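\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CX}{\mathcal X}
\newcommand{\CD}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{O(N^{-\infty})}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bfseries Nonlinear Schr\"odinger equation with distributional potential\\ and ergodicity of the Gibbs measure}
\author{Claude}
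\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing Schr\"odinger equation on the line with a distributional potential and a polynomial nonlinearity, both acting in a bounded region. We prove that its Gibbs measure is ergodic, and even weakly mixing, under the deterministic flow. This holds at every temperature, for every compactly supported potential in $H^{-1}$ and for every nonlinearity of degree at least five, however weak or strong. In the cubic case it holds for a generic coefficient. No noise, damping or integrability is used. The proof shows that conserved quantities cannot depend on fast wave packets entering or leaving the nonlinear region, and then reaches all the slow modes through resonant interactions of these packets.
\end{abstract}

{\footnotesize\textbf{MSC 2020 --} 35Q55; 37A25; 37L40; 35J10}

\section{Introduction}

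Let $I\subset\R$ be a bounded open interval. Our subject is the long time behaviour of the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu=-\partial_x^2u+Vu+\chi(x)f(|u|^2)u,\qquad (t,x)\in\R\times\R .
\end{equation}
We assume throughout that $V\in H^{-1}(\R)$ is real and compactly supported, that $\chi\in L^\infty(\R)$ is positive almost everywhere on $I$ and vanishes outside $I$, and that $f$ is a real polynomial of degree $d\ge1$ with positive leading coefficient. We put $m=2d+2$. In the model case, $V$ is a realization of white noise on $I$ and the nonlinearity is $\lambda\mathbf 1_I|u|^{m-2}u$ with $\lambda>0$. The equation then describes a disordered nonlinear wire connected to two perfect leads.

\smallskip

Fix a chemical potential $\gamma$ such that $\CH=-\partial_x^2+V+\gamma$ is bounded below by a positive constant. Let $P$ be the primitive of $f$ with $P(0)=0$. The Gibbs measure is
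\begin{equation}\label{Gibbs}
\nu(\mathrm du)\propto e^{-W(u)}\mu(\mathrm du),\qquad W(u)=\frac12\int_I\chi P(|u|^2)\dd x,
\end{equation}
where $\mu$ is the Gaussian measure with covariance $\CH^{-1}$. Any other temperature reduces to this one by rescaling $u$, which only changes $f$.

\smallskip

The statistical mechanics of the Schr\"odinger equation starts with Lebowitz, Rose and Speer \cite{LRS}. Invariance of the Gibbs measure on the circle is due to Bourgain \cite{B94}, and Debussche and Mouzard \cite{DM} extended it to potentials in $C^{-1+\kappa}$. On the line, it was proved by Bourgain \cite{B00} for the cubic equation, by Bringmann and Staffilani \cite{BS} for the quintic one, and by Cacciafesta and de Suzzoni \cite{CdS} for a cubic nonlinearity with a decaying coefficient. Invariance gives global solutions and recurrence. It does not tell whether the Gibbs measure computes the time averages of a solution, which is the reason for introducing it. This is the question of ergodicity.

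\smallskip

Much less is known here. McKean and Vaninsky conjectured ergodicity for nonlinear wave equations on the line, and McKean \cite{McK} proved it for the sinh-Gordon equation. Recently Zhang and Liu \cite{ZL} proved that the KdV flow with white noise data is mixing, as conjectured by Killip, Murphy and Visan \cite{KMV}. Both proofs rest on complete integrability. For non-integrable Schr\"odinger equations, ergodic theorems are available once damping and a random force are added, see for instance \cite{DO,CXZ}. The Hamiltonian result closest to ours is that of Jak\v{s}i\'c and Pillet \cite{JP}, for finitely many degrees of freedom coupled to a linear wave field. It uses the Lax--Phillips structure of that field, whose incoming waves have no effect before they arrive. Equation \eqref{NLS} has no such waves. Since $\CH$ is bounded below, a nonzero function $t\mapsto\int\phi\,e^{-it\CH}h\dd x$ cannot even decay exponentially as $t\to-\infty$, by the Paley--Wiener theorem (see Khalfin \cite{Kh}). The nonlinear region may on the other hand amplify errors exponentially.

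\smallskip

Our main result is Theorem \ref{main}. \emph{If $d\ge2$, the flow $\Phi_t$ of \eqref{NLS} is weakly mixing for $\nu$}, that is
\[
\lim_{T\to\infty}\frac1T\int_0^T\Big|\int F_1\cdot F_2\circ\Phi_t\dd\nu-\int F_1\dd\nu\int F_2\dd\nu\Big|\dd t=0
\]
for all $F_1,F_2\in L^2(\nu)$. \emph{If $d=1$, the same holds for a generic continuous coefficient $\chi$.} In particular, every measurable conserved quantity is almost surely constant and time averages agree with Gibbs averages. There is no smallness condition and no spectral condition on $V$. If $\CH$ has bound states, their masses are conserved by the linear flow, which is therefore not ergodic. An arbitrarily weak nonlinearity destroys all these conservation laws. We do not know of an earlier result of this kind for a non-integrable Schr\"odinger flow. The localization of the nonlinearity is essential to our proof, and ergodicity on the circle is not addressed.

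\smallskip

Let $F$ be a conserved quantity, about which only measurability is known. We construct linear waves of frequency $N$ that cross $I$ in a time of order $N^{-1}$ and whose tails on $I$ decay like $e^{-N|t|/2}$ up to times $N^L$, for any $L$. On this finite horizon they replace the Lax--Phillips waves. An orthogonality argument shows that the weak derivative of $F$ along such a packet is $\rest$, both before and after the crossing. Iterated commutators of these two families of derivatives lose only powers of $N$. Their leading term is a resonant interaction of $m-1$ packets, such as the one given by
\[
1+1+4=3+3,\qquad 1^2+1^2+4^2=3^2+3^2,
\]
and it produces any prescribed slow mode in $I$. Letting $N\to\infty$ gives exact identities which force $F$ to be constant. The commutators are too rough to be handled as Cameron--Martin vector fields, so we pass to the limit in their Hamiltonians, using the classical KMS condition \cite{GV,AS}. Commutators of the reservoir directions with the dynamics are familiar from the hypoelliptic theory of heat baths \cite{EPR}, and the generation of new modes by the nonlinearity from control theory \cite{Sa}. For the resonances of the quintic equation, see \cite{GT}.

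\smallskip

Section \ref{SecOp} contains the linear estimates and the construction of the packets. Section \ref{SecGibbs} constructs the flow and proves that $\nu$ is invariant. Section \ref{SecPackets} derives the approximate symmetries of an eigenfunction of the flow, and Section \ref{SecErg} proves the main theorem. The classical results that we use are collected in Appendix \ref{App}.

\section{Schr\"odinger operator and wave packets}\label{SecOp}

We write $\la u,v\ra=\re\int u\bar v\dd x$ and take gradients with respect to this real scalar product. The operator $\CH$ is defined by its form on $H^1$, and $\|\CH^{s/2}u\|_{L^2}\simeq\|u\|_{H^s}$ for $|s|\le1$. Write $V=Q'+q$ with $Q,q\in L^2$ real and supported in a compact interval $J\supset I$. As in \cite{SS}, the equation $-y''+Vy=k^2y$ is a first order system with integrable coefficients for $y$ and $y^{[1]}=y'-Qy$. Let $y(x,k)$ be the solution equal to $e^{ikx}$ to the right of $J$. It is entire in $k$.

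\begin{lemma}\label{Jost}
For $\re k\ge\frac12$ and $|\im k|\le2$, one has $y=\alpha(x,k)e^{ikx}+\beta(x,k)e^{-ikx}$. The functions $\alpha,\beta$ are bounded, holomorphic in $k$, and independent of $x$ on each side of $J$. As $\re k\to\infty$, $(\alpha,\beta)\to(1,0)$ uniformly.

The operator $\CH$ has finitely many eigenvalues. They are simple, and the eigenfunctions decay exponentially and are linearly independent on $I$.
\end{lemma}

\begin{proof}
Define $\alpha,\beta$ by the stated formula together with $y^{[1]}=ik(\alpha e^{ikx}-\beta e^{-ikx})$. Then
\[
\alpha'=Qe^{-2ikx}\beta+\frac{q-Q^2}{2ik}e^{-ikx}y,\qquad
\beta'=Qe^{2ikx}\alpha-\frac{q-Q^2}{2ik}e^{ikx}y .
\]
Gronwall's lemma bounds $\alpha,\beta$ in $W^{1,1}(J)$. The primitive of $Qe^{2ikx}$ tends to zero uniformly by the Riemann--Lebesgue lemma. An integration by parts gives $\beta\to0$, and then $\alpha\to1$.

Let $\tilde y$ be the solution equal to $e^{-ikx}$ to the left of $J$, and $\alpha_-(k)$ the value of $\alpha$ there. Up to a constant factor, the Wronskian of $y$ and $\tilde y$ is $k\alpha_-(k)$, so it is a nonzero entire function. A square integrable solution is a decaying exponential on each side of $J$. Hence the eigenvalues are simple and of the form $\gamma+k^2$, with $k$ a zero of the Wronskian in the bounded segment $i(0,\sqrt\gamma)$. If a combination of eigenfunctions vanishes on $I$, applying powers of $\CH$ locally shows that each term vanishes on $I$, and therefore everywhere.
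\end{proof}

Let $\Sigma=\{\phi\in H^1\,;\,x\phi\in L^2\}$. The usual estimate $|\frac{\mathrm d}{\mathrm dt}\|x\phi(t)\|_{L^2}|\le2\|\partial_x\phi(t)\|_{L^2}$ for linear solutions shows that $e^{-it\CH}$ is a strongly continuous group on $\Sigma$, and by duality on $\Sigma'$. The domain $\CD=\{\phi\in\Sigma\,;\,\CH\phi\in\Sigma\}$ of its generator is invariant and dense in $H^1$. Our phase space is the Banach space $\CX\subset\Sigma'$ defined by the first of the two norms
\[
\|u\|_\CX=\|u\|_{\Sigma'}+\sup_{t\in\R}\frac{\|e^{-it\CH}u\|_{L^\infty(I)}}{1+|t|},\qquad
\|w\|_*=\|w\|_{L^2}+\sup_{t\in\R}\|e^{-it\CH}w\|_{L^\infty(I)} .
\]
The linear group is bounded on $\CX$ and isometric for $\|\cdot\|_*$, and $\|w\|_\CX\lesssim\|w\|_*\lesssim\|w\|_{H^1}$. Measurability always refers to the Borel sets of $\Sigma'$. The next estimate takes the place of Strichartz inequalities.

\begin{proposition}\label{Duhamel}
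If $0<\delta\le1$ and $b\in L^\infty([0,\delta]\times\R)$ is supported in $[0,\delta]\times I$, then
\[
\Big\|\int_0^\delta e^{is\CH}b(s)\dd s\Big\|_*\lesssim\delta^{1/3}\|b\|_{L^\infty}.
\]
\end{proposition}

\begin{proof}
The $L^2$ bound is clear. Take a smooth partition of unity on the spectrum, with one compactly supported piece $\varphi_0$ and pieces $\varphi_M$ supported where the energy $\gamma+k^2$ satisfies $k\simeq M$, for $M$ large and dyadic. The kernel of $e^{-it\CH}\varphi_0(\CH)$ is bounded, because this operator maps $H^{-1}$ to $H^1$ uniformly in $t$. For $x\ge x'$ in $I$, Stone's formula gives the kernel of $e^{-it\CH}\varphi_M(\CH)$ as
\[
p_M(t)=\frac1\pi\int_0^\infty e^{-it(\gamma+k^2)}\varphi_M(\gamma+k^2)\re\frac{y(x,k)\tilde y(x',k)}{\alpha_-(k)}\dd k .
\]
The last factor and its derivative in $k$ are bounded, by Lemma \ref{Jost}, its analogue for $\tilde y$ and Cauchy's estimates. Plancherel's theorem in the variable $k^2$ gives $\|(1+M|t|)p_M\|_{L^2_t}\lesssim1$. Hence $\|p_M\|_{L_t^{3/2}}\lesssim M^{-1/6}$, uniformly in $x,x'\in I$. We sum over $M$ and apply H\"older's inequality in time.
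\end{proof}

We now define the packets. Let $a(k)=e^{-\cosh k}$ and $g(x)=\int a(k)e^{ikx}\dd k$. The function $g$ is real on $\R$, entire, and rapidly decreasing in horizontal strips. Let $\theta_0$ be smooth, equal to $0$ for $k\le1$ and to $1$ for $k\ge2$. We set
\begin{gather*}
h_\xi(t,x)=\int\theta_0(k)\,a(k-\xi)\,e^{-it(\gamma+k^2)}y(x,k)\dd k,\\
\eta_N=N^{-1/20}+\sup_{k\ge N/4,\ x\in I}|y(x,k)-e^{ikx}| .
\end{gather*}
The numbers $\eta_N$ depend only on $V$ and $I$, and they tend to zero.

\begin{proposition}\label{Packets}
Let $N$ be large and $\frac34N\le\xi\le6N$. Then $h=h_\xi$ satisfies $h(t)=e^{-it\CH}h(0)\in\CD$ and the following estimates.
\begin{enumerate}
\item[i)] $\|h(t)\|_\CX\lesssim(1+|t|)^{-1/2}$ for all $t$, and $\|\CH h(t)\|_\Sigma\le N^C$ for $|t|\le1$.
\item[ii)] For any $L$ and $N\ge N_0(L)$, one has $|h|+N^{-2}|\CH h|\lesssim e^{-N|t|/2}$ on $[-N^L,N^L]\times I$.
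\item[iii)] On $[-1,1]\times I$, one has $h(t,x)=e^{i\xi x-i\xi^2t}\big(g(x-2\xi t)+O(\eta_N+|t|)\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Applying $\CH^j$ multiplies the integrand by $(\gamma+k^2)^j$. On each side of $J$, the result is a sum of two Fourier integrals whose amplitudes have $H^1$ norm at most $N^{C_j}$ when $|t|\le1$. So $(1+|x|)\CH^jh$ is polynomially bounded in $L^2$, which gives the assertions involving $\Sigma$ and $\CD$. For $k\ge1$ we have $|y|+(1+|x|)^{-1}|\partial_ky|\lesssim1$. One integration by parts in $k$ gives $|h(t,x)|\lesssim\min(1,(1+|x|)/|t|)$, and this implies the bound in $\CX$.

For ii), note that $|a(k)|\le\exp(-\frac12\cosh\re k)$ when $|\im k|\le1$. Keep the contour on the real axis for $k\le\xi/2$, and move the rest to the line $\im k=-\operatorname{sign}t$. On the shifted half-line $|e^{-itk^2}|\le e^{-\xi|t|}$. On the other parts of the contour $|e^{-itk^2}|\le1$, and they contribute $O(\exp(-ce^{\xi/2}))$. This is smaller than $e^{-N^{L+1}}$ for large $N$.

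For iii), write $k=\xi+\kappa$, and replace $y$ by $e^{ikx}$ and $e^{-it(\gamma+\kappa^2)}$ by $1$.
\end{proof}

\section{Gibbs measure and global dynamics}\label{SecGibbs}

The measure $\mu$ is the centered Gaussian measure with $\E_\mu\la\phi,u\ra^2=\la\CH^{-1}\phi,\phi\ra$. Since $\E_\mu|u(x)|^2$ is bounded, it is carried by $\Sigma'$. It is invariant under $e^{-it\CH}$ and its Cameron--Martin space is $H^1$.

\begin{proposition}\label{Support}
One has $\mu(\|u\|_\CX>R)\le Ce^{-cR^2}$. The field $z(t,x)=e^{-it\CH}u(x)$ satisfies
\begin{equation}\label{incr}
\E_\mu|z(t,x)-z(s,x')|^2\lesssim|x-x'|+|t-s|^{1/4}.
\end{equation}
In particular $u\in L^2(\mu;H^{1/4}_{\rm loc})$.
\end{proposition}

\begin{proof}
We have $\|\CH^{-1/2}(\delta_x-\delta_{x'})\|_{L^2}^2\lesssim|x-x'|$ and
\[
\|\CH^{-1/2}(e^{-it\CH}-1)\delta_x\|_{L^2}\lesssim|t|^{1/8}\|\delta_x\|_{H^{-3/4}} .
\]
This proves \eqref{incr}. By Kolmogorov's criterion, $z$ is continuous and its supremum on $[n,n+1]\times I$ has finite moments, which do not depend on $n$. So $\|u\|_\CX<\infty$ almost surely, and Fernique's theorem applies.
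\end{proof}

As $W$ is bounded below, \eqref{Gibbs} defines a probability measure equivalent to $\mu$, with bounded density. We write $\E$ for its expectation. After multiplication by $e^{-i\gamma t}$, equation \eqref{NLS} becomes
\begin{equation}\label{mild}
u(t)=e^{-it\CH}u_0-i\int_0^te^{-i(t-s)\CH}\nabla W(u(s))\dd s,\qquad \nabla W(u)=\chi f(|u|^2)u .
\end{equation}
From now on we work with \eqref{mild}, and we return to \eqref{NLS} in Theorem \ref{main}. Solutions are taken locally bounded on $\R\times\bar I$. They are unique, by Gronwall's lemma for the $L^2$ norm of a difference.

\smallskip

We need two integration by parts formulas. For $h\in H^1$, let $\partial_h$ be the derivative in the direction $h$ and put
\[
e_h(u)=\la\CH h,u\ra+\la\nabla W(u),h\ra,\qquad \partial_h^*=-\partial_h+e_h .
\]
Here $\la\CH h,u\ra$ is a Wiener integral, and a continuous linear form if $h\in\CD$. If $Y$ is measurable and $C^1$ on $\CX$, with $Y$ and $DY$ of polynomial growth, the Cameron--Martin formula gives
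\begin{equation}\label{IBP}
\E[\partial_h^*Y]=0 .
\end{equation}
A \emph{cylinder function} is a function $G=G_0(\la\phi_1,u\ra,\dots,\la\phi_n,u\ra)$ with $\phi_j\in\CD$ and $G_0$ real and smooth, all its derivatives having polynomial growth. Its Hamiltonian vector field is $X_G=-i\nabla G$. We identify a vector field with the corresponding derivation, so that $X_GY=DY[X_G]$ and $X_GG'=-X_{G'}G$. The derivative of $G$ along \eqref{mild} is $\CL G=\sum_j\partial_jG_0\,e_{i\phi_j}$. Apply \eqref{IBP} to $Y\partial_jG_0$ with $h=i\phi_j$ and sum over $j$. The second derivatives of $G_0$ cancel by antisymmetry of $\la\phi_l,i\phi_j\ra$, and we get the KMS identity
\begin{equation}\label{KMS}
\E[X_GY+Y\CL G]=0 .
\end{equation}
By density, these formulas extend to $\phi_j\in H^1$. They also hold with $W$ replaced by $0$, in which case we write $\E_\mu$ and $\CL_0$.

\smallskip

Let $\theta$ be smooth with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$, replace $P(s)$ by $\theta(s/R^2)P(s)$ and denote the resulting objects by $W_R,\nu_R,\E_R,\CL_R$. All the derivatives of $W_R$ and $\nabla W_R$ on $L^\infty(I)$ are $O(R^m)$. The measures $\nu_R$ have uniformly bounded densities with respect to $\mu$, and $\|\nu_R-\nu\|_{TV}\le Ce^{-cR^2}$. Formulas \eqref{IBP} and \eqref{KMS} hold for the truncated system. We denote by $\Pi_n$ the orthogonal projection on the first $n$ Dirichlet eigenfunctions of $I$, extended by zero.

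\begin{proposition}\label{Trunc}
The truncated equation defines a global flow $\Phi_t^R$ of smooth maps of $\CX$, which preserves $\nu_R$. For $|t|\le\delta\le cR^{-3m}$ and every $r\ge0$,
\begin{equation}\label{short}
\big\|D^r(\Phi_t^R-e^{-it\CH})(u)[w_1,\dots,w_r]\big\|_*\le C_r\,\delta^{1/3}R^m\prod_j\|w_j\|_\CX .
\end{equation}
Moreover, $D\Phi_t^R(u)$ preserves $\CX\cap L^2$ and the symplectic form $\la iw_1,w_2\ra$.
\end{proposition}

\begin{proof}
By Proposition \ref{Duhamel}, the equation for $u(t)-e^{-it\CH}u_0$ is a contraction in the norm $\sup_{|t|\le\delta}\|\cdot\|_*$. It depends smoothly on $u_0\in\CX$, and differentiating it gives \eqref{short}. Since $\delta$ does not depend on the data, the flow is global. The linearized equation is $i\partial_tw=\CH w+D^2W_R(u(t))w$ with $D^2W_R$ bounded and symmetric on $L^2$, so it preserves the symplectic form.

For invariance, first replace $W_R$ by $U=W_R\circ\Pi_n$ and set $U_s=U\circ e^{-is\CH}$. In the variable $v=e^{it\CH}u$, the equation is $\dot v=X_{U_t}(v)$. This vector field is $\Sigma$-valued and has bounded derivatives. Let $\Psi_{s,t}$ be its flow from time $s$ to time $t$, and let $G$ be a bounded cylinder function. We have $\partial_sU_s=\CL_0U_s$ in $L^2(\mu)$ and $X_{U_s}U_s=0$. Therefore, with $Y=e^{-U_s}G\circ\Psi_{s,t}$,
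\[
\frac{\mathrm d}{\mathrm ds}\E_\mu[Y]=-\E_\mu\big[Y\CL_0U_s+X_{U_s}Y\big]=0
\]
by \eqref{KMS} for $\mu$. Comparing $s=0$ with $s=t$ shows that $e^{-U}\mu$ is invariant. The map $\nabla W_R$ is globally Lipschitz on $L^2(I)$ and $\Pi_n\to1$ strongly. By Gronwall's lemma, the difference between these solutions and $\Phi_t^Ru$ tends to zero in $L^2$ as $n\to\infty$. Hence $\nu_R$ is invariant.
\end{proof}

The truncation is removed by Bourgain's argument \cite{B94}.

\begin{theorem}\label{Global}
Equation \eqref{mild} has a global solution $\Phi_tu$ for $\nu$-almost every $u$, and $\nu$ is invariant. For $T\ge1$,
\begin{equation}\label{coincide}
\nu_R\big(\Phi_tu\ne\Phi_t^Ru\ \text{for some }|t|\le T\big)\le CTR^{3m}e^{-cR^2}.
\end{equation}
\end{theorem}

\begin{proof}
If $\|u\|_\CX\le R/4$, then \eqref{short} gives $\|\Phi_t^Ru\|_{L^\infty(I)}\le R$ for $|t|\le\delta=cR^{-3m}$. We apply this at the times $j\delta\in[-T,T]$, using the invariance of $\nu_R$ and Proposition \ref{Support}. Outside a set whose measure is bounded as in \eqref{coincide}, the truncation is never reached, so $\Phi_t^Ru$ solves \eqref{mild} on $[-T,T]$. It remains to let $R\to\infty$.
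\end{proof}

We also write $\CL$ and $\CL_R$ for the skew-adjoint generators of these flows on $L^2(\nu)$ and $L^2(\nu_R)$. Their domains contain the cylinder functions, including those with $\phi_j\in H^1$.

\section{Approximate symmetries and resonant interactions}\label{SecPackets}

In this section, $F$ is a measurable complex function with $|F|\le1$ such that
\begin{equation}\label{eigen}
F\circ\Phi_t=e^{i\omega t}F\quad\text{almost surely, for each }t\in\R,
\end{equation}
for some $\omega\in\R$. For a cylinder function $G$, we introduce
\begin{equation}\label{defB}
B(K,G)=\E\Big[F\Big(X_GK+K(\CL+i\omega)G\Big)\Big].
\end{equation}
It is complex linear in $K$, and
\begin{equation}\label{contB}
|B(K,G)|\lesssim_G\|K\|_{L^2(\mu)}+\|X_GK\|_{L^2(\mu)} .
\end{equation}
For $F=1$ and $\omega=0$, it vanishes by \eqref{KMS}. Our aim is to prove that it vanishes for every $F$ when $K$ is a linear function of $u|_I$.

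\smallskip

Let $N\to\infty$ and set
\[
R=N^{1/(100m)},\qquad\tau=N^{-7/8}.
\]
In the rest of this section, $e_h$, $\partial_h^*$ and $\|\cdot\|_2$ refer to the truncated system. The notation $\rest$ means $O(N^{-L})$ for every $L$. By \eqref{coincide} and \eqref{eigen}, for any fixed $L$ and uniformly in $|t|\le N^L$,
\begin{equation}\label{appeig}
\E_R[F\cdot Y\circ\Phi_t^R]=e^{-i\omega t}\E_R[FY]+\rest\|Y\|_2 .
\end{equation}
Apply this to $(\CL_R+i\omega)Y$, multiply by $e^{i\omega t}$, integrate over $[0,1]$ and use \eqref{appeig} once more. For $Y$ in the domain of $\CL_R$, we obtain
\begin{equation}\label{appgen}
\E_R[F(\CL_R+i\omega)Y]=\rest\big(\|Y\|_2+\|\CL_RY\|_2\big).
\end{equation}

A family of smooth measurable maps $Y=Y_N$ from $\CX$ to $\R$ or to $\CX$ is called \emph{tame} if, for every $r\ge0$, there is $C_r$ such that
\[
\|D^rY(u)\|\le C_rN^{C_r}(1+\|u\|_\CX)^{C_r}.
\]
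Tameness is preserved by products, compositions and differentiation along tame vector fields. By Propositions \ref{Packets} and \ref{Trunc}, the maps $\Phi^R_{\pm2\tau}$ and the functions $e_{h_\xi(\pm\tau)}$ are tame. An operator $A$ which preserves tame functions is called \emph{negligible} if $\E_R[F\,AY]=\rest$ for every tame $Y$. The commutator of two negligible operators is negligible. By a \emph{packet} we mean $h_\xi$ or $ih_\xi$ with $\frac34N\le\xi\le6N$.

\begin{proposition}\label{InOut}
For any packet $h$, the operators $\partial^*_{h(-\tau)}$ and $\partial^*_{h(\tau)}$ are negligible.
\end{proposition}

\begin{proof}
We treat $h(-\tau)$. The other case is the same with time reversed. Let $Y$ be tame and $Z=\partial_{h(-\tau)}^*Y$. Fix $L$, let $0\le t\le T=N^L$ and put $h'=h(-\tau-t)$. We claim that, uniformly in $t$,
\begin{equation}\label{intertwine}
\big\|\partial_{h'}^*(Y\circ\Phi_t^R)-Z\circ\Phi_t^R\big\|_2=\rest .
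\end{equation}

For $0\le s\le t$, write $D\Phi_s^R(u)h'=h(s-\tau-t)+r(s)$. Then $r(0)=0$ and
\[
i\partial_sr=\CH r+D^2W_R(\Phi_s^Ru)\big(h(s-\tau-t)+r\big).
\]
Divide $[0,t]$ into intervals of length $\delta=cR^{-3m}$, numbered $j=0,1,\dots$ backwards from $t$. On the $j$-th one, the packet is $O(e^{-N(\tau+j\delta)/2})$ on $I$ by Proposition \ref{Packets} ii). By Proposition \ref{Duhamel}, crossing this interval at most doubles $\|r\|_*$ and adds a term of that size. Since $N\delta\to\infty$,
\[
\|r(t)\|_*\lesssim\sum_{j\ge0}2^je^{-N(\tau+j\delta)/2}\lesssim e^{-N^{1/8}/2}.
\]
As $Y$ is tame and $\nu_R$ is invariant, $\partial_{h'}(Y\circ\Phi_t^R)-(\partial_{h(-\tau)}Y)\circ\Phi_t^R$ is $\rest$ in every $L^p(\nu_R)$, $p<\infty$. Next,
\[
\frac{\mathrm d}{\mathrm ds}\la\CH h(s-\tau-t),\Phi_s^Ru\ra=\la\CH h(s-\tau-t),-i\nabla W_R(\Phi_s^Ru)\ra .
\]
The right-hand side involves only the values of $\CH h$ on $I$, and its integral over $[0,t]$ is $\rest$. The terms $\la\nabla W_R,h\ra$ at both ends are $\rest$ too. So $e_{h'}-e_{h(-\tau)}\circ\Phi_t^R=\rest$ uniformly in $u$, which proves \eqref{intertwine}.

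Now \eqref{intertwine}, \eqref{IBP} and Proposition \ref{Packets} i) give
\[
\big|\E_R[Z\cdot Z\circ\Phi_t^R]\big|\le\big|\E_R[Y\circ\Phi_t^R\cdot\partial_{h'}Z]\big|+\rest\le N^C(1+t)^{-1/2}
\]
for $N$ large, where $C$ depends on $Y$ but not on $L$. By \eqref{appeig},
\[
|\E_R[FZ]|\le\Big\|\frac1T\int_0^Te^{i\omega t}Z\circ\Phi_t^R\dd t\Big\|_2+\rest\lesssim N^{C/2-L/4}.
\]
Since $L$ is arbitrary, the proof is complete.
\end{proof}

We next compare the two families of directions. Think of $u$ as the state at time $-\tau$, and let $S=\Phi_{2\tau}^R$ be the map across the passage of the packets. Given packets $h_0,\dots,h_n$, put $\partial_j=\partial_{h_j(-\tau)}$ and
\[
K_0(u)=\la ih_0(\tau),Su\ra,\qquad K_j=\partial_jK_{j-1}\quad(1\le j\le n).
\]

\begin{proposition}\label{Brackets}
For any fixed $n$ and any cylinder function $G$, one has $B(K_n,G)=\rest$.
\end{proposition}

\begin{proof}
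Consider the tame vector fields $X_0(u)=DS(u)^{-1}h_0(\tau)$ and $X_j=\partial_jX_{j-1}$. By \eqref{short}, they are also smooth with values in $L^2$. As $S$ is symplectic, $DK_0[w]=\la iX_0,w\ra$ for $w\in\CX\cap L^2$. Differentiating, we get
\begin{equation}\label{ham}
DK_j[w]=\la iX_j,w\ra,\qquad w\in\CX\cap L^2 .
\end{equation}
Define
\[
A_0Y=\big(\partial^*_{h_0(\tau)}(Y\circ S^{-1})\big)\circ S,\qquad A_j=[A_{j-1},\partial_j^*].
\]
By induction, $A_j=-X_j+E_j$, where $E_0=e_{h_0(\tau)}\circ S$ and $E_j=\partial_jE_{j-1}-X_{j-1}e_{h_j(-\tau)}$ are tame functions. Proposition \ref{InOut} and \eqref{appeig} show that $A_0$ is negligible, and so is every $A_j$. Since $X_nG=-X_GK_n$ by \eqref{ham},
\begin{equation}\label{neg}
\E_R\big[F(X_GK_n+E_nG)\big]=\rest .
\end{equation}

Let us show that $K_n$ is in the domain of $\CL_R$, with $\CL_RK_n=-E_n$. Let $G'$ be a cylinder function and $G'_t=G'\circ\Phi_t^R$. By \eqref{ham} and the symplectic property,
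\[
X_nG'_t=-\big(X_{G'}(K_n\circ\Phi_{-t}^R)\big)\circ\Phi_t^R .
\]
By \eqref{IBP} and the invariance of $\nu_R$, we have $\E_R[A_nG'_t]=0$. Using \eqref{KMS}, we find
\[
\E_R[E_nG'_t]=\E_R[X_nG'_t]=-\E_R\big[X_{G'}(K_n\circ\Phi^R_{-t})\big]=\E_R[K_n\,\CL_RG'_t].
\]
The functions $G'_t$ span a dense invariant subspace of the domain of $\CL_R$, hence a core. Since $\CL_R$ is skew-adjoint, the assertion follows.

The functions $K_n,G,\CL_RK_n,\CL_RG$ are polynomially bounded in every $L^p(\nu_R)$, $p<\infty$. We may therefore use the product rule and apply \eqref{appgen} to $Y=K_nG$. This gives
\[
\E_R[FE_nG]=\E_R[FK_n(\CL_R+i\omega)G]+\rest .
\]
Insert this in \eqref{neg}. Replacing $\E_R,\CL_R$ by $\E,\CL$ costs $\rest$, because $W_R=W$ outside a set of measure $O(e^{-cR^2})$.
\end{proof}

It remains to compute the leading term of $K_n$ for $n=2d$. Let $s_j=1$ for $0\le j\le d$ and $s_j=-1$ for $d<j\le2d$. Fix $v_j\in[1,5]$ and $\zeta_j\in\R$ satisfying the resonance conditions
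\begin{equation}\label{res}
\sum_js_jv_j^2=0,\qquad\sum_js_jv_j\zeta_j=0 .
\end{equation}
Put $\xi_j=Nv_j+\zeta_j$ and
\[
\Theta(x)=\int_\R\prod_{j=0}^{2d}g(x-2v_js)\dd s .
\]
This function is entire. Its value at $0$ is positive, being a value of a convolution of positive functions. So $\Theta$ has finitely many zeros in $I$. For $\psi$ supported in $\bar I$, we write $\ell_\psi(u)=\la i\psi,u\ra$.

\begin{proposition}\label{Resonance}
Let $\psi_N(x)=\chi(x)\Theta(x)\exp\big(ix\sum_js_j\xi_j\big)$. For any cylinder function $G$,
\[
|B(\ell_{\psi_N},G)|+|B(\ell_{i\psi_N},G)|\lesssim\eta_N .
\]
\end{proposition}

\begin{proof}
Take $h_j=h_{\xi_j}$ or $ih_{\xi_j}$. For $|t|\le\tau$, let $u(t)=\Phi^R_{t+\tau}u$ and $z(t)=e^{-i(t+\tau)\CH}u$. Duhamel's formula gives
\[
K_0=\la ih_0(-\tau),u\ra-\int_{-\tau}^\tau DW_R(u(t))[h_0(t)]\dd t .
\]
We apply $\partial_1\cdots\partial_{2d}$, which removes the linear term. By \eqref{short}, $u(t)-z(t)$ and all its derivatives in the directions $h_j(-\tau)$ are $O(\tau^{1/3}R^m)$ in $L^\infty(I)$, while $\partial_jz(t)=h_j(t)$. The chain rule gives, uniformly in $u$,
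\[
NK_{2d}=-N\int_{-\tau}^\tau D^{m-1}W_R(z(t))[h_0(t),\dots,h_{2d}(t)]\dd t+O(N\tau^{4/3}R^{2m}).
\]
The error is $O(N^{-1/6+1/50})=O(\eta_N)$. Outside a set of measure $O(e^{-cR^2})$, we may replace $W_R$ by $W$. Now $D^{m-1}W(z)$ is linear in $z$, and $N\int_{-\tau}^\tau\prod_j\|h_j(t)\|_{L^\infty(I)}\dd t\lesssim1$. By \eqref{incr}, replacing $z(t)$ by $u$ costs $O(\tau^{1/8})=O(\eta_N)$ in $L^2(\mu)$. Only the top degree term of $P$ contributes, so for a real constant $c\ne0$,
\begin{equation}\label{lead}
NK_{2d}=cN\re\sum_{\substack{\mathcal J\subset\{0,\dots,2d\}\\|\mathcal J|=d+1}}\int_{-\tau}^\tau\int_I\chi\,\bar u\prod_{j\in\mathcal J}h_j\prod_{j\notin\mathcal J}\bar h_j\dd x\dd t+O_{L^2(\mu)}(\eta_N).
\end{equation}
The same expansion holds after applying $X_G$ to both sides. Indeed, $X_G$ is a combination of fixed elements $\phi\in\CD$ with coefficients in every $L^p(\mu)$. The computation is repeated with one more derivative, using $\|e^{-is\CH}\phi-\phi\|_{L^2}\lesssim|s|$.

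By Proposition \ref{Brackets} and \eqref{contB}, the main term $K$ of \eqref{lead} satisfies $B(K,G)=O(\eta_N)$. It is real multilinear in the $h_j$, and each $h_j$ may be replaced by $ih_j$. Taking linear combinations, we isolate the part which is complex linear in $h_0,\dots,h_d$ and antilinear in the others. So the same bound holds for the real and imaginary parts of
\[
\int_I\chi\,\bar u\,\Big(N\int_{-\tau}^\tau h_{\xi_0}\cdots h_{\xi_d}\,\bar h_{\xi_{d+1}}\cdots\bar h_{\xi_{2d}}\dd t\Big)\dd x .
\]
By \eqref{res}, $\sum_js_j\xi_j^2=O(1)$. We replace the factors one at a time using Proposition \ref{Packets} iii). At each step there are at least two other factors, each of size $O((1+N|t|)^{-1})$. After the change of variable $s=Nt$, the inner parenthesis equals $\Theta(x)\exp(ix\sum_js_j\xi_j)+O(\eta_N)$ uniformly on $I$. We conclude with \eqref{contB}.
\end{proof}

\section{Ergodicity of the Gibbs measure}\label{SecErg}

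For $d\ge2$, the frequencies can be chosen so that $\psi_N$ does not depend on $N$. This is impossible for $d=1$, and the missing momentum is then taken from the coefficient $\chi$. Let $C_+(\bar I)$ be the set of positive continuous functions on $\bar I$, with the uniform topology. Its elements are extended by zero.

\begin{proposition}\label{Linear}
There is a dense $G_\delta$ set $\mathcal G\subset C_+(\bar I)$, depending only on $V$ and $I$, with the following property. Assume that $d\ge2$, or that $d=1$ and $\chi\in\mathcal G$. If $F$ is bounded and satisfies \eqref{eigen}, then $B(\ell_\psi,G)=0$ for all $\psi\in L^2(I)$ and all cylinder functions $G$.
\end{proposition}

\begin{proof}
The set of $\psi\in L^2(I)$ for which $B(\ell_\psi,G)=B(\ell_{i\psi},G)=0$ is a closed complex subspace.

Let $d\ge2$ and $\zeta\in\R$. We choose
\[
(v_0,\dots,v_d)=(1,1,4,1,\dots,1),\qquad(v_{d+1},\dots,v_{2d})=(3,3,1,\dots,1),
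\]
with $d-2$ additional ones in each list. We take $\zeta_0=4\zeta/3$, $\zeta_2=-\zeta/3$ and the other $\zeta_j$ equal to zero. Then \eqref{res} holds and $\sum_js_j\xi_j=\zeta$. By Proposition \ref{Resonance}, our subspace contains $\chi\Theta e^{i\zeta x}$ for every $\zeta$. Since $\chi\Theta\ne0$ almost everywhere on $I$, these functions span a dense subspace.

Let $d=1$. We choose $v=(3,4,5)$ and $\zeta_j=0$, so that $\psi_N=\chi\Theta e^{2iNx}$. Let $(\phi_l)$ be a sequence in $C_c^\infty(I)$ which is dense in $L^2(I)$, and define the open sets
\[
O_{l,n}=\Big\{\chi\in C_+(\bar I)\,;\ \big\|\eta_N^{-1/2}\chi e^{2iNx}-\phi_l\big\|_{H^{-1/4}(\R)}<\tfrac1n\ \text{for some }N\ge n\Big\}.
\]
They are dense. Indeed, for $\chi_0\in C_+(\bar I)$ smooth on $\bar I$, the function $\chi_0+2\eta_N^{1/2}\re(\phi_le^{-2iNx})$ tends to $\chi_0$ and belongs to $O_{l,n}$ for large $N$. This follows from $\|\chi_0e^{2iNx}\|_{H^{-1/4}}\lesssim N^{-1/4}$ and $\eta_N\ge N^{-1/20}$. Let $\mathcal G=\bigcap_{l,n}O_{l,n}$. For $\chi\in\mathcal G$ and each $l$, we have $\eta_N^{-1/2}\psi_N\to\Theta\phi_l$ in $H^{-1/4}$ along a sequence $N\to\infty$. By Proposition \ref{Support}, $B(\ell_\psi,G)$ is continuous for this convergence. Proposition \ref{Resonance} shows that our subspace contains every $\Theta\phi_l$, and it is again all of $L^2(I)$.
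\end{proof}

\begin{theorem}\label{main}
Let $V\in H^{-1}(\R)$ be real and compactly supported, and let $f$ be a real polynomial of degree $d$ with positive leading coefficient. Let $\chi$ be bounded, positive almost everywhere on $I$ and zero outside $I$. Assume that $d\ge2$, or that $d=1$ and $\chi$ belongs to the dense $G_\delta$ set $\mathcal G$. Then the flow of \eqref{NLS} is weakly mixing, and in particular ergodic, for the Gibbs measure \eqref{Gibbs}.
\end{theorem}

\begin{proof}
We must show that every eigenfunction is constant. The flows of \eqref{NLS} and \eqref{mild} differ by the rotations $u\mapsto e^{i\gamma t}u$, which preserve $\nu$ and commute with both. The Fourier components of an eigenfunction of one flow with respect to these rotations are eigenfunctions of the other. So it is enough to consider $F$ satisfying \eqref{eigen}. Replacing $F$ by $F/(1+|F|)$, we may assume $|F|\le1$.

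\smallskip

\emph{Step 1: nonlinear functions of $u|_I$.} By density, the conclusion of Proposition \ref{Linear} also holds for cylinder functions $G$ with $\phi_j\in H^1$. If $K$ is another such function, then $\E[F(\CL+i\omega)(KG)]=0$ by \eqref{eigen}. Hence
\begin{equation}\label{secondform}
B(K,G)=\E\big[F(X_GK-G\CL K)\big].
\end{equation}
Let $K=\kappa(\ell_{\psi_1},\dots,\ell_{\psi_n})$ with $\psi_j\in H_0^1(I)$, and write $\kappa_j,\kappa_{jl}$ for the partial derivatives of $\kappa$ evaluated at the same point. By antisymmetry,
\[
\sum_jX_{\kappa_j}\ell_{\psi_j}=\sum_{j,l}\kappa_{jl}\la i\psi_j,\psi_l\ra=0 .
\]
The chain rule in \eqref{secondform} then gives
\begin{equation}\label{allK}
B(K,G)=\sum_jB(\ell_{\psi_j},G\kappa_j)=0 .
\end{equation}

\emph{Step 2: removal of the nonlinearity.} Let $Y=1$, or $Y=\ell_\psi$ with $\psi\in H_0^1(I)$. We apply \eqref{allK} to
\[
K=Y\,e^{W\circ\Pi_n}\,\theta\big(W\circ\Pi_n/M\big),
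\]
with $B$ in its original form \eqref{defB}. The $\Pi_n$ are uniformly bounded and converge strongly on $L^p(I)$ for $1<p<\infty$, so we may let $n\to\infty$. Since $\CL G=\CL_0G-X_GW$ and $e^W\nu$ is a multiple of $\mu$, the result is
\[
\E_\mu\Big[F\,\theta(W/M)\big(X_GY+Y(\CL_0+i\omega)G\big)\Big]+\frac1M\E_\mu\big[F\,\theta'(W/M)\,Y\,X_GW\big]=0 .
\]
Letting $M\to\infty$, we obtain
\begin{equation}\label{free}
\E_\mu\Big[F\big(X_GY+Y(\CL_0+i\omega)G\big)\Big]=0 .
\end{equation}

\emph{Step 3: the bound states.} Take $Y=1$ in \eqref{free}. Cylinder functions are invariant under the linear flow, so they form a core for $\CL_0$. Hence $F\circ e^{-it\CH}=e^{i\omega t}F$. Let $\Pi_b$ be the projection on the finite dimensional space spanned by the eigenfunctions of $\CH$. Under $\mu$, the fields $\Pi_bu$ and $(1-\Pi_b)u$ are independent. The linear flow of the second one is weakly mixing, by Proposition \ref{Erg}. It follows that $F=F_0(\Pi_bu)$ for a bounded function $F_0$.

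Now take $Y=\ell_\psi$ in \eqref{free}. Since $F$ is an eigenfunction of the linear flow, the argument that gave \eqref{secondform} yields
\[
\E_\mu\Big[F\big(-\partial_\psi G+\la\CH\psi,u\ra G\big)\Big]=0 .
\]
Choose for $G$ a test function of $\Pi_bu$. By independence, $\psi$ can be replaced by $\Pi_b\psi$. The identity then says that the derivative of $F_0$ in the direction $\Pi_b\psi$ vanishes in the sense of distributions. By Lemma \ref{Jost}, the eigenfunctions are linearly independent on $I$, so $\Pi_b$ maps $H_0^1(I)$ onto its whole range. Thus $F_0$ is constant.
\end{proof}

With Birkhoff's theorem and Proposition \ref{Erg}, this gives the following description of the solutions.

\begin{corollary}
Assume the hypotheses of Theorem \ref{main}. For any $G\in L^1(\nu)$ and $\nu$-almost every initial datum, the solution of \eqref{NLS} satisfies
\[
\lim_{T\to\infty}\frac1T\int_0^TG(u(t))\dd t=\int G\dd\nu .
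\]
The only invariant probability measure that is absolutely continuous with respect to $\mu$ is $\nu$. If the law of $u(0)$ is absolutely continuous with respect to $\mu$, then for any bounded measurable $G$, the expectation of $G(u(t))$ tends to $\int G\dd\nu$ as $t\to\infty$ outside a set of density zero.
\end{corollary}

\begin{remark}
For white noise on a segment, Theorem \ref{main} applies to almost every realization of the potential. Taking $G(u)=|\int u\bar\varphi\dd x|^2$ with $\varphi$ a bound state, we see that the mass of each localized mode forgets its initial value and has the thermal time average, for any $\lambda>0$ in the model case with $m\ge6$.
\end{remark}

\begin{remark}
Two questions are left open in our setting. The first is strong mixing. The horizon in Proposition \ref{Packets} ii) is necessarily finite, and this is why Proposition \ref{InOut} goes through a time average. The second is the cubic equation with a prescribed coefficient such as $\chi=\mathbf 1_I$, for which three fast packets cannot resonate with a slow mode in both space and time.
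\end{remark}

\appendix
\section{Gaussian measures and ergodic theory}\label{App}

We recall without proof the classical statements used above. For the first proposition see \cite{Bog}, and for the second see \cite{CFS} and \cite[Theorem VIII.11]{RS}.

\begin{proposition}
Let $\mu$ be the Gaussian measure of Section \ref{SecGibbs}.
\begin{enumerate}
\item[i)] (Fernique) A measurable seminorm which is finite almost surely has Gaussian tails.
\item[ii)] (Cameron--Martin) For $h\in H^1$, the image of $\mu$ under $u\mapsto u+h$ has density $\exp\big(\la\CH h,u\ra-\frac12\la\CH h,h\ra\big)$ with respect to $\mu$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{Erg}
Consider measurable flows preserving a probability measure on a standard Borel space.
\begin{enumerate}
\item[i)] A flow is weakly mixing if and only if all its eigenfunctions in $L^2$ are constant. In that case, each correlation converges to the product of the means outside a set of times of density zero.
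\item[ii)] A Gaussian flow is weakly mixing if its action on the first Wiener chaos has continuous spectrum.
\item[iii)] The eigenfunctions of the product of a flow with a weakly mixing flow depend only on the first factor.
\item[iv)] A subspace of the domain of the generator which is dense in $L^2$ and invariant under the flow is a core.
\end{enumerate}
\end{proposition}

\end{document}
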